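\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\K{{\mathbb{K}}}
\def\Qb{{\overline{\mathbb{Q}}}}
\def\A{{\mathcal{A}}}
\def\T{{\mathcal{T}}}
\def\Mod{{\rm Mod}}
\def\GL{{\rm GL}}
\def\Aut{{\rm Aut}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Finite index subgroups of mapping class groups]
{Low-dimensional linear representations of finite index subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The known results on low-dimensional representations of the mapping class group depend on relations between individual Dehn twists. They are lost on passing to subgroups of finite index, which have many more representations of dimension linear in the genus. We prove that, for every constant $D$ and all large $g$, no finite index subgroup of the mapping class group of genus $g$ embeds in $\GL(n,\C)$ with $n\leq Dg$. The bound on $g$ is independent of the index. We give applications to algebraic group actions and to nonorientable surfaces.
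\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}

\section{Introduction}

Let $\Mod(S)$ be the mapping class group of a compact connected oriented surface $S$ of genus $g$, possibly with boundary and marked points. For $g\geq 3$ it is not known whether $\Mod(S)$ is linear, but its small representations are well understood. By Franks--Handel~\cite{fh} and Korkmaz~\cite{k1}, those of dimension less than $2g$ are trivial. Korkmaz~\cite{k2} showed that a faithful one has dimension at least $3g-2$. After further work of Kaufmann--Salter--Zhang--Zhong~\cite{kszz} and Brevidelli~\cite{b1,b2}, Kim and Wan~\cite{kw} proved that this dimension grows faster than every polynomial in $g$.

To prove linearity it would suffice to represent one subgroup of finite index faithfully, and Farb~\cite[Section~6]{farb} stressed that it is the low-dimensional representations of these subgroups that one wants to understand. The results above give no bound that is uniform over such subgroups, since induction multiplies the dimension by the index. Nor do their proofs carry over: a subgroup of finite index need not contain any Dehn twist, and the powers of twists that it does contain need not be conjugate in it. In fact the picture is quite different. Each nontrivial irreducible representation, of degree $r$, of a finite quotient of the closed surface group gives a representation of dimension $(2g-2)r$ of a finite index subgroup, on the homology of a cover~\cite{loo,gllm}. As far as we know, all previous lower bounds valid for arbitrary finite index subgroups are linear in $g$. Our main result is a superlinear one.

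\begin{Theorem}\label{thm:1}
For every $D$ there is $g_0$ with the following property. Let $S$ have genus $g\geq g_0$, let $\Gamma$ be any finite index subgroup of $\Mod(S)$, and let $n\leq Dg$. Then the kernel of every homomorphism $\Gamma\to\GL(n,\C)$ contains a nonabelian free group.
\end{Theorem}

The theorem does not decide the linearity problem, and the proof gives no estimate for $g_0$.

The mapping class group of a closed surface of genus $g\geq3$ acts faithfully on the ${\rm SL}_2$ character variety, which has dimension $6g-6$. The next result says that no faithful action of comparable dimension can come, even virtually, from a linear algebraic group.

\begin{Corollary}\label{cor:2}
For every $D$ the following holds for all large $g$. If a complex linear algebraic group $G$ acts faithfully on an irreducible variety of dimension at most $Dg$, then no finite index subgroup of $\Mod(S)$ embeds in $G$.
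\end{Corollary}

\begin{Theorem}\label{thm:3}
Theorem~\ref{thm:1} also holds for nonorientable surfaces of genus $g$.
\end{Theorem}

As in~\cite{fh,k1}, we attach subspaces of the representation to curves and subsurfaces. The conjugacy of Dehn twists is replaced by averaging over the cosets of $\Gamma$. In a limit as $g\to\infty$, an exchangeability argument in the spirit of de Finetti's theorem shows that these subspaces behave like twisted chains on the surface (Section~\ref{sec:limit}). From them we reconstruct a random representation of the surface group, of bounded rank (Section~\ref{sec:local}). Poincar\'e recurrence for heights, Zhang's theorem on small points~\cite{zh} and a theorem of Landesman and Litt~\cite{ll} make this representation triangular on some subsurface (Section~\ref{sec:heights}). Heights and small points were used to study linear groups by Breuillard~\cite{br}. Finally, the unfaithfulness of the Magnus representation, due to Suzuki~\cite{su}, produces a kernel (Section~\ref{sec:proof}).

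\section{Algebraic preliminaries}

The commutator subgroup of a group $G$ is denoted by $G'$.

\begin{lemma}\label{lem:mult}
Let $V$ be a finite dimensional complex representation of $G_1\times G_2$, and let $B$ be a composition factor of $V|_{G_2}$ of multiplicity one. Then $B$ is not a composition factor of $\sum_{f\in G_1'}(f-1)V$.
\end{lemma}

\begin{proof}
In the image of $\C[G_2]$, choose a primitive idempotent $e$ with $eB\neq0$. For a submodule $U$, the multiplicity of $B$ in $U$ is $\dim eU$. The line $eV$ is preserved by $G_1$, so it is fixed pointwise by $G_1'$. Thus $e(f-1)V=0$ for $f\in G_1'$.
\end{proof}

Given a nonprincipal ultrafilter on the positive integers, let $\K$ be the ultrapower of $\Qb$. It is an algebraically closed field containing $\Qb$. The logarithmic Weil height extends to a function $\hgt$ from $\K$ to the ultrapower of $\mathbb R$. For any $\theta\geq1$ in the latter, the elementary height inequalities show that
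\[
\K_\theta=\{z\in\K:\ \hgt z\leq n\theta \text{ for some } n\in\mathbb N\}
\]
is an algebraically closed subfield. If $\theta$ is infinite, then the $z$ for which $\hgt z/\theta$ is infinitesimal also form a subfield. Let $\T\subset\K^*$ be the group of elements of infinitesimal height. Its torsion subgroup is the group $\mu$ of roots of unity in $\Qb$.

\begin{lemma}\label{lem:zhang}
Elements of $\T$ that are distinct modulo $\mu$ are linearly independent over $\Qb$.
\end{lemma}

\begin{proof}
Let $X\subset\mathbb G_m^k$ be the smallest subvariety defined over $\Qb$ that contains $z=(z_1,\ldots,z_k)\in\T^k$. It is irreducible. For every real $\epsilon>0$ the Zariski closure of the points of $X(\Qb)$ of height less than $\epsilon$ contains $z$, so it equals $X$. Zhang's theorem~\cite{zh} states that such an $X$ is a translate of a subtorus by a torsion point. The coordinate functions on $X$ are therefore roots of unity times characters of the subtorus. If the $z_i$ are distinct modulo $\mu$, these characters are distinct, and hence linearly independent.
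\end{proof}

We also use two known theorems.

\begin{theorem}[Procesi~\cite{pr}]\label{thm:pr}
For every $r$ there is $N$ such that, in characteristic zero, the trace of any product of given $r\times r$ matrices is a universal polynomial over $\mathbb Q$ in the traces of their products of length at most $N$.
\end{theorem}

\begin{theorem}[{Landesman--Litt~\cite[Theorem~1.2.1]{ll}}]\label{thm:ll}
Let $W$ be a surface of genus $h$, possibly with punctures. If the conjugacy class of $\tau:\pi_1W\to\GL(k,\C)$ has finite orbit under $\Mod(W)$ and $k<\sqrt{h+1}$, then $\tau$ has finite image.
\end{theorem}

\section{Mapping class groups and normal subgroups}

Let $S_g$ be the surface of genus $g\geq2$ with one boundary component, and let $\Delta\subset\Mod(S_g)$ be the central subgroup generated by the boundary twist. A representation of a finite index subgroup of $\Mod(S_g)$ is \emph{almost faithful} if its kernel lies in $\Delta$. Let $d(g)\leq\infty$ be the least dimension of an almost faithful complex representation of a finite index subgroup. We shall prove that $d(g)/g\to\infty$.

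An element of $\Mod(S_g)$ fixing every isotopy class of simple closed curves lies in $\Delta$ (see~\cite{fm} for this and other standard facts). So if $S_g$ is embedded in a surface $S$, orientable or not, and its boundary does not bound a disc, then the kernel of $\Mod(S_g)\to\Mod(S)$ lies in $\Delta$.

\begin{lemma}\label{lem:normal}
Let $\Gamma$ have finite index in $\Mod(S_g)$, and let $N_1,\ldots,N_k$ be normal subgroups of $\Gamma$ not contained in $\Delta$. Then $N_1\cap\cdots\cap N_k$ contains a nonabelian free group.
\end{lemma}

\begin{proof}
It suffices to take $k=2$, allowing $N_1=N_2$. The group $\Mod(S_g)/\Delta$ lies in $\Aut(\Pi)$, where $\Pi$ is the closed surface group, and it contains $\Pi$. Write $\bar\Gamma$ and $\bar N_i$ for the images, and put $P=\bar\Gamma\cap\Pi$. Since roots in $\Pi$ are unique, no nontrivial automorphism centralizes $P$. Hence $\bar N_i\cap P\neq1$. A nontrivial normal subgroup of the surface group $P$ has trivial centralizer in $P$ and contains a nonabelian free group. Thus $[\bar N_1\cap P,\bar N_2\cap P]$ contains a nonabelian free group, which lifts to $N_1\cap N_2$.
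\end{proof}

\begin{lemma}\label{lem:factor}
An almost faithful representation has an almost faithful composition factor. Moreover, $d(g)\geq\lfloor g/2\rfloor$.
\end{lemma}

\begin{proof}
The intersection of the kernels of the composition factors acts unipotently, so it is solvable. Lemma~\ref{lem:normal} gives the first claim. For the second, take $\lfloor g/2\rfloor$ disjoint copies of $S_2$. The Zariski closures of the images of the corresponding subgroups have commuting nonsolvable Lie algebras. So $\mathfrak{gl}_{d(g)}$ contains $\lfloor g/2\rfloor$ commuting copies of $\mathfrak{sl}_2$.
\end{proof}

\begin{lemma}\label{lem:magnus}
For every $r$ there is a free subgroup $F_r\subset\Mod(S_2)$ of rank two with the following property. If $\eta:\pi_1S_2\to G$ is a homomorphism and $G'$ is nilpotent of class at most $r$, then $\eta\circ f=\eta$ for all $f\in F_r$.
\end{lemma}

\begin{proof}
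Let $\pi=\pi_1S_2$, based on the boundary. The kernel $M$ of the action on $\pi/\pi''$ is nontrivial~\cite{su}, and even infinitely generated~\cite{cf}. So it is not contained in $\Delta$, and it contains a nonabelian free group. The group $M$ acts trivially on $\pi/\pi'$ and on each quotient $\gamma_k(\pi')/\gamma_{k+1}(\pi')$ of the lower central series of $\pi'$. Its image in $\Aut(\pi/\gamma_{r+1}(\pi'))$ is therefore nilpotent. We take $F_r$ in the kernel.
\end{proof}

We now fix some terminology. Let $\Sigma$ be the boundary connected sum of infinitely many one-holed tori, and let $\Mod(\Sigma)$ be its group of compactly supported mapping classes. The base point $*$ is regarded as a short interval of $\partial\Sigma$, ordered from left to right.

A \emph{loop} is a nonseparating simple arc with both ends on $*$. A finite set of disjoint loops is \emph{admissible} if its complement is connected, that is, if its homology classes are independent. Two admissible sets whose ends have the same pattern on $*$ are equivalent under $\Mod(\Sigma)$. An admissible pair is \emph{separated}, \emph{nested} or \emph{linked}, according as this pattern is $\gamma\gamma\delta\delta$, $\delta\gamma\gamma\delta$ or $\gamma\delta\gamma\delta$. Unless we say otherwise, a loop is oriented from its left end to its right end.

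A \emph{window} is a compact subsurface with one boundary component that meets $\partial\Sigma$ in a subinterval of $*$. A \emph{handle} is a window of genus one. A \emph{row} is a sequence of disjoint windows, ordered from left to right. Unions are always thickened along $*$, so the union of a finite row is a window. A product of loops, taken in order from distinct windows of a row, is a loop. An \emph{infinite window} is the union of an infinite row of handles, and its \emph{tails} are obtained by deleting initial segments of the row. The surface $\Sigma$ is itself the union of a row of handles $A_1,A_2,\ldots$, and $A_k$ contains loops $a_k,b_k$ with pattern $a_kb_ka_kb_k$.

The next lemma is a pigeonhole argument of Dunfield and Thurston~\cite{dt}.

\begin{lemma}\label{lem:pigeon}
Let $\Theta$ be an infinite window. For every homomorphism from $\pi_1\Theta$ to a finite group, $\Theta$ contains an infinite window whose fundamental group lies in the kernel.
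\end{lemma}

\begin{proof}
Let the group have order $q$. In a row of $q$ handles, two of the products $1,a_1,a_1a_2,\ldots,a_1\cdots a_q$ have the same image, so some loop $a_i\cdots a_k$ is in the kernel. Hence a window of genus $q^2$ contains a row of $q$ handles whose first loops $a'_k$ are all in the kernel. In the same way some $b'_i\cdots b'_k$ is in the kernel. It is linked with $a_i'$, and the two loops span a handle. Apply this to an infinite row of windows of genus $q^2$.
\end{proof}

\section{Subspaces attached to subsurfaces}\label{sec:limit}

Let $V$ be a representation of a finite index subgroup $\Gamma$ of $\Mod(S_g)$. For a subsurface $Y$, let $\Gamma_Y$ consist of the elements of $\Gamma$ supported in $Y$, and put
\[
V(Y)=\sum_{f\in\Gamma_Y'}(f-1)V .
\]
This subspace increases with $Y$, and $fV(Y)=V(fY)$ for $f\in\Gamma$. Theorem~\ref{thm:1} will follow from a statement about arbitrary representations.

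\begin{proposition}\label{prop:main}
Let $D$ be a positive integer and let $f_1,f_2$ generate $F_{10D}$. The following holds for all large $g$. Let $\Gamma$ have index $m<\infty$ in $\Mod(S_g)$, and let $V$ be a complex representation of $\Gamma$ with $\dim V\leq Dg$. Then there are
\begin{itemize}
\item a subsurface $Y$ of genus at most $g/5$ with one boundary component,
\item an embedding of $S_2$ in the complement of $Y$, and
\item two noncommuting words of length at most $2m$ in $f_1,f_2$,
\end{itemize}
such that the images of these words lie in $\Gamma$ and generate a group acting on $V/V(Y)$ through a metabelian quotient.
\end{proposition}

Until the proposition is proved in Section~\ref{sec:proof}, we assume that there is a counterexample $(\Gamma,V)$ for each $g$ in an infinite set, and we fix a nonprincipal ultrafilter containing this set.

We may take the counterexamples to be representations over $\Qb$. Indeed, for fixed $g$ there are finitely many choices of the three items up to the action of $\Gamma$. For each choice, some element $w$ of the second derived subgroup satisfies
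\[
\dim\big(V(Y)+(w-1)V\big)>\dim V(Y),
\]
and this is witnessed by a nonzero minor. The matrix entries of $\Gamma$ generate a finitely generated ring, which has a homomorphism to $\Qb$ killing none of these minors. Such a specialization does not increase $\dim V(Y)$, so it is again a counterexample.

\subsubsection{The limit space}
Give $\Omega_g=\Gamma\backslash\Mod(S_g)$ the uniform probability measure. Choose a representative $\varphi$ of each $x\in\Omega_g$, and put $V_x(Y)=V(\varphi Y)$. Another representative changes all these subspaces by a single linear automorphism. For $\psi\in\Mod(S_g)$, the family $V_{x\psi}(\,\cdot\,)$ is isomorphic to the family $V_x(\psi\,\cdot\,)$. Thus two configurations of subsurfaces that differ by a mapping class give random configurations of subspaces with the same distribution.

Let $e(k)$ be the mean of $\dim V_x(Y)$ when $Y$ has genus $k$ and one boundary component. Choose $k_0$ maximizing $e(k)-10Dk$. Since $e(0)=0$ and $e(k_0)\leq Dg$, we have $k_0\leq g/10$. Also
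\begin{equation}\label{eq:growth}
e(k_0+k)-e(k_0)\leq10Dk\qquad(0\leq k\leq g-k_0).
\end{equation}
Let $Y_0$ be a subsurface of genus $k_0$ with one boundary component in the interior of $S_g$. Attach $\Sigma$ to $\partial Y_0$ along $*$. Along another interval of $\partial Y_0$ attach one-holed tori $B_1,B_2,\ldots$, and put $Y_j=Y_0\cup B_1\cup\cdots\cup B_j$. Any finite part of this picture fits in $S_g$ when $g$ is large.

Let $\Omega$ be the ultraproduct of the sets $\Omega_g$, with its Loeb measure~\cite{loeb}. Recall that ultraproducts of subsets and of functions are called \emph{internal}. Internal sets are measurable, and every measurable set contains internal subsets of nearly the same measure. The countable group $\Mod(\Sigma)$ acts on $\Omega$ preserving the measure. For $x\in\Omega$ the ultraproducts of the spaces $V_x(\,\cdot\,)$, denoted in the same way, are vector spaces over $\K$.

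Let $P$ be a finite union of disjoint loops and windows in $\Sigma$. Writing $Y_i\cup P$ for a regular neighborhood, and omitting $x$ from the notation, define for $i\leq j$
\[
C_{ij}(P)=\frac{V_x(Y_i\cup P)+V_x(Y_j)}{V_x(Y_j)},\qquad
C(P)=\frac{\bigcup_jV_x(Y_j\cup P)}{\bigcup_jV_x(Y_j)} .
\]
Here $i$ and $j$ are ordinary integers. By~\eqref{eq:growth}, $\dim C_{ij}(P)$ has finite mean. It is nonincreasing in $j$ and nondecreasing in $i$, and
\[
\dim C(P)=\lim_{i\to\infty}\lim_{j\to\infty}\dim C_{ij}(P).
\]
When this is finite, the map $C_{ij}(P)\to C(P)$ is an isomorphism provided that $i$ is large and $j$ is large in terms of $i$, both depending on $x$.

All statements below hold for almost every $x$. An almost sure statement remains so after applying an element of $\Mod(\Sigma)$ to the loops and windows in it.

\begin{lemma}\label{lem:add}
\begin{enumerate}
\item The dimension of $C(P)$ has finite mean. For a handle the mean is at most $10D$.
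\item If $A$ is a handle and $P$ lies in a window forming a row with $A$, in either order, then $C(P\cup A)=C(P)\oplus C(A)$.
\item If $I\cup\{\delta\}$ is admissible and all ends of $I$ lie between those of $\delta$, then $C(I)\cap C(\delta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean of $\dim C_{ij}(A)$ is at most the ultralimit of $e(k_0+j+1)-e(k_0+j)$. By~\eqref{eq:growth}, the lower limit of these numbers as $j\to\infty$ is at most $10D$. This proves (1) for a handle.

In the situation of (2), the pair $(Y_i\cup A\cup P,\,Y_j\cup A)$ differs by a mapping class from $(Y_{i+1}\cup P,\,Y_{j+1})$. Hence $\dim C(P\cup A)/C(A)$ has the same distribution as $\dim C(P)$. Induction on the genus of a window now gives (1).

It remains, for (2), to show that $C(P)\cap C(A)=0$. Both $A$ and the tori $B_k$, $k>i$, are attached to the arc of $\partial Y_i$ lying outside the interval spanned by $P$. So the pair $(Y_i\cup P,\,Y_j\cup A)$ differs by a mapping class from $(Y_i\cup P,\,Y_{j+1})$. Consider the images of $V_x(Y_i\cup P)$ modulo $\bigcup_jV_x(Y_j)$ and modulo $\bigcup_jV_x(Y_j\cup A)$. Their dimensions are finite and have the same distribution, and the second image is a quotient of the first. The quotient map is therefore almost surely injective. As $i$ is arbitrary, $C(P)\cap C(A)=0$.

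In (3), $\delta$ is a nonseparating arc in the complement of $Y_j\cup I$. Both of its ends lie on the arc of $\partial Y_j$ outside the interval spanned by $I$. Sliding them along this arc does not change $Y_j\cup\delta$ up to isotopy. So a mapping class fixing $Y_j\cup I$ takes $Y_j\cup\delta$ to a subsurface between $Y_j$ and $Y_{j+1}$. The argument of the last paragraph applies.
\end{proof}

\begin{lemma}\label{lem:loops}
All the spaces $C(\gamma)$, for loops $\gamma$, have the same dimension $r=r(x)$. The spaces attached to the loops of an admissible set are linearly independent. For an admissible pair, $C(\gamma\cup\delta)=C(\gamma)\oplus C(\delta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:add}(2), the space $C(a_1\cup a_2)$ lies in
\[
\big(C(a_1)\oplus C(A_2)\big)\cap\big(C(A_1)\oplus C(a_2)\big)=C(a_1)\oplus C(a_2).
\]
This proves the last claim for separated pairs. A nested pair has the same neighborhood as a separated pair, and its two spaces are independent by Lemma~\ref{lem:add}(3). Since all $C(\gamma)$ have the same mean dimension, the last claim follows for nested pairs. Thus, if $\gamma,\delta$ are separated, then $C(\gamma)$ and $C(\delta)$ have the common complement $C(\gamma\delta)$ in $C(\gamma\cup\delta)$, and so have the same dimension. Any two loops are separated from a third, which gives the first claim.

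Next we show that
\begin{equation}\label{eq:indep}
C(I)\cap C(\gamma)=0\quad\text{if $I\cup\{\gamma\}$ is admissible and $\gamma\notin I$.}
\end{equation}
The complement of $I\cup\gamma$ is connected and has infinite genus. So for any $m$ we can take $m$ parallel copies of $\gamma$ and make each of them pass over its own one-holed torus in this complement. The resulting loops $\gamma_1,\ldots,\gamma_m$ form an admissible set, they are pairwise nested, and each $I\cup\{\gamma_k\}$ is equivalent to $I\cup\{\gamma\}$. The spaces $C(\gamma_k)$ are independent by Lemma~\ref{lem:add}(3). Hence
\[
\sum_{k=1}^m\dim\big(C(I)\cap C(\gamma_k)\big)\leq\dim C(I).
\]
Taking means and letting $m\to\infty$ gives~\eqref{eq:indep}, and with it the second claim.

It remains to treat one linked pair. Put $c=b_1a_2$, which is linked with both $a_1$ and $b_2$. A neighborhood of $a_1\cup c\cup b_2$ is a two-holed torus, equivalent to a neighborhood of $A_1\cup a_2$. By~\eqref{eq:indep} and a comparison of mean dimensions,
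\[
C(a_1\cup c\cup b_2)=C(a_1\cup c)\oplus C(b_2)\subset C(A_1)\oplus\big(C(a_2)+C(b_2)\big).
\]
The space $C(c\cup b_2)$ lies in this one, and it also lies in $C(b_1\cup A_2)=C(b_1)\oplus C(A_2)$. Therefore
\[
C(c\cup b_2)\subset C(b_1)+C(a_2)+C(b_2)=C(b_1)+C(c)+C(b_2).
\]
Since $C(c\cup b_2)\cap C(b_1)=0$ by~\eqref{eq:indep}, we get $C(c\cup b_2)=C(c)\oplus C(b_2)$.
\end{proof}

In particular, the space attached to a window is the direct sum of the spaces attached to its standard loops. The mean of $r$ is at most $5D$, so $r\leq10D$ with probability at least $1/2$.

\section{A representation of the surface group}\label{sec:local}

Choose an infinite window $\Sigma'\subset\Sigma$ that is disjoint from $a_1\cup a_2$ and is attached between the ends of $a_1$ and those of $a_2$. Put $E=C(a_1)$, and let $C$ be the sum of all the spaces $C(\gamma)$.

\begin{proposition}\label{prop:local}
For almost every $x$ there is a homomorphism
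\[
\hat\rho_x:\pi_1\Sigma'\to\GL(C\oplus E),\qquad
\hat\rho_x(\gamma)=\begin{pmatrix}1&J_\gamma\\0&\rho_x(\gamma)\end{pmatrix},
\]
such that $C(\gamma)=J_\gamma(E)$ for every loop $\gamma$ in $\Sigma'$. For $\psi\in\Mod(\Sigma')$, the representation $\rho_{x\psi}$ is isomorphic to $\rho_x\circ\psi$.
\end{proposition}

\begin{proof}
In this proof loops may have either orientation. Call oriented loops $\gamma,\delta$ \emph{adjacent} if they form an admissible pair and their initial ends are consecutive among their four ends. Then $\gamma$, $\delta$ and $\gamma^{-1}\delta$ bound a triangle, and any two of them form an admissible pair. By Lemma~\ref{lem:loops} there is a unique isomorphism $T_{\delta\gamma}:C(\gamma)\to C(\delta)$ with
\[
C(\gamma^{-1}\delta)=\{T_{\delta\gamma}v-v:\ v\in C(\gamma)\}.
\]
Clearly $T_{\gamma\delta}=T_{\delta\gamma}^{-1}$. Suppose that $\gamma,\delta,\epsilon$ form an admissible triple whose three initial ends are consecutive in some order. Then $\gamma^{-1}\delta$, $\delta^{-1}\epsilon$ and $\gamma^{-1}\epsilon$ bound a triangle. So $C(\gamma^{-1}\epsilon)$ lies in both $C(\gamma^{-1}\delta)+C(\delta^{-1}\epsilon)$ and $C(\gamma)+C(\epsilon)$. Since $C(\gamma),C(\delta),C(\epsilon)$ are independent, this says that
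\begin{equation}\label{eq:cocycle}
T_{\epsilon\gamma}=T_{\epsilon\delta}T_{\delta\gamma}.
\end{equation}

Put $p=a_1^{-1}$ and $q=a_2$. These are adjacent. Let $\gamma$ be an oriented loop in $\Sigma'$. If it starts at its left end, then it is adjacent to $p$, and we put $\iota_\gamma=T_{\gamma p}$. Otherwise it is adjacent to $q$, and we put $\iota_\gamma=T_{\gamma q}T_{qp}$. In both cases $\iota_\gamma$ is an isomorphism from $E$ to $C(\gamma)$. We claim that
\begin{equation}\label{eq:frame}
T_{\delta\gamma}\iota_\gamma=\iota_\delta\quad\text{for adjacent $\gamma,\delta$ in $\Sigma'$.}
\end{equation}
Choose a loop $w$ in $\Sigma$ such that $\{p,q,\gamma,\delta,w\}$ is admissible, $w$ starts between the initial ends of $\gamma$ and $\delta$, and $w$ ends to the right of both ends of $q$. Then~\eqref{eq:cocycle} applies to the triples $\{p,w,q\}$ and $\{\gamma,w,\delta\}$. It applies to $\{p,\gamma,w\}$ if $\gamma$ starts at its left end, and to $\{\gamma,w,q\}$ otherwise. In either case $T_{w\gamma}\iota_\gamma=T_{wp}$. Likewise $T_{w\delta}\iota_\delta=T_{wp}$, and~\eqref{eq:frame} follows.

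Define $J_\gamma$ and $\rho_x(\gamma)$ by
\[
J_\gamma=-\iota_{\gamma^{-1}}=\iota_\gamma\,\rho_x(\gamma).
\]
Then $\hat\rho_x(\gamma^{-1})=\hat\rho_x(\gamma)^{-1}$. Let $\gamma_1,\gamma_2,\gamma_3$ be loops bounding a triangle, with $\gamma_1\gamma_2\gamma_3=1$. For every $v_3\in E$ there are unique $v_1,v_2\in E$ with $\sum\iota_{\gamma_k}v_k=0$. By~\eqref{eq:frame} at each corner of the triangle, $\iota_{\gamma_k}v_k=J_{\gamma_k}v_{k+1}$, that is, $v_k=\rho_x(\gamma_k)v_{k+1}$, with indices modulo three. Hence
\[
\rho_x(\gamma_1)\rho_x(\gamma_2)=\rho_x(\gamma_3^{-1}),\qquad
J_{\gamma_1}\rho_x(\gamma_2)+J_{\gamma_2}=J_{\gamma_3^{-1}}.
\]
In other words, $\hat\rho_x(\gamma_1\gamma_2)=\hat\rho_x(\gamma_1)\hat\rho_x(\gamma_2)$.

Consider the homomorphism that agrees with $\hat\rho_x$ on the standard free basis of $\pi_1\Sigma'$. Any two maximal admissible sets in a window are related by handle slides (see~\cite{bene}), and a slide replaces one side of a triangle by another. So this homomorphism agrees with $\hat\rho_x$ on every loop. The last assertion of the proposition holds because $\Mod(\Sigma')$ fixes $p$ and $q$.
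\end{proof}

Each trace $\tr\rho_x(\gamma)$ is computed from finitely many spaces $C(P)$, and therefore from the spaces $C_{ij}(P)$ for suitable $i$ and $j$. So, up to a null set, $\Omega$ is a countable union of measurable sets on each of which this trace agrees with an internal function. It follows that constructible conditions on traces, and inequalities between their heights, define measurable sets.

\section{Triangularity on a subsurface}\label{sec:heights}

This section is devoted to the following statement.

\begin{proposition}\label{prop:tri}
For almost every $x$ with $r(x)\leq10D$, there is a window $Z\subset\Sigma'$ of genus two such that $\rho_x(\pi_1Z)$ is triangularizable.
\end{proposition}

The invariant measure is used only through the next lemma.

\begin{lemma}\label{lem:rec}
Almost every $x$ with $r(x)\leq10D$ has the following properties.
\begin{enumerate}
\item Let $\psi\in\Mod(\Sigma')$, let $Q\subset\pi_1\Sigma'$ be finite, and put
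\[
\Phi(k)=\sum_{\gamma\in Q}\hgt\tr\rho_x(\psi^k\gamma).
\]
Then $\Phi(k)\leq\Phi(0)$ for infinitely many $k\in\Z$.
\item Let $W\subset\Sigma'$ be a window and let $\sigma$ be a composition factor of $\rho_x|_{\pi_1W}$. If the character of $\sigma\otimes\sigma^*$ takes values in $\Qb$, then it has finite orbit under $\Mod(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\psi$, $Q$ and $k_1\geq1$. The set of $x$ such that $\Phi(k)>\Phi(0)$ for all $|k|\geq k_1$ cannot contain both $x$ and $x\psi^k$ with $k\geq k_1$. By Poincar\'e recurrence it is null. This proves (1).

There are countably many pairs $(W,\chi)$, where $\chi$ is the character of a representation of $\pi_1W$ and takes values in $\Qb$. Let $\Omega_\chi$ be the set of $x$ with $r(x)\leq 10D$ for which $\chi$ arises as in (2). The sets $\Omega_\chi$ attached to one $\Mod(W)$-orbit have equal measure, and no $x$ lies in more than $10D$ of them. So they are null if the orbit is infinite.
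\end{proof}

Fix such an $x$. Among the infinite windows $\Theta\subset\Sigma'$, choose one for which the Zariski closure $G$ of $\rho_x(\pi_1\Theta)$ has least dimension. By Lemma~\ref{lem:pigeon} we may assume that $G$ is connected. Then every infinite window in $\Theta$ has dense image in $G$. By the Lie--Kolchin theorem, it suffices to prove that $G$ is solvable.

For a window $W\subset\Theta$, finite or infinite, let $L(W)\subset G$ be the set of images of its loops, oriented from left to right. A rational representation $\tau$ of $G$ is also regarded as a representation of $\pi_1\Theta$. Let $\A_\tau$ be the linear span of $\tau(G)$. We say that $W$ \emph{spans} $\tau$ if $\tau(L(W))$ spans $\A_\tau$.

\begin{lemma}\label{lem:span}
\begin{enumerate}
\item Let $\Theta_1$ be a tail of $\Theta$, and let $\mathcal F$ be a finite dimensional space of regular functions on $G$. If $W$ is a large initial part of $\Theta_1$, then no nonzero element of $\mathcal F$ vanishes on $L(W)$. In particular, large initial parts span any given $\tau$.
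\item Let $\tau$ be semisimple, and let $W$ be the union of a row of three windows that span $\tau$. If a subfield $\Bbbk\subset\K$ contains the traces of $\tau(L(W))$, then it contains the traces of $\tau(\pi_1W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $\Theta_2$ runs through the tails of $\Theta_1$, the closures of the sets $L(\Theta_2)$ decrease. So they are eventually equal to one closed set $X$. Multiplying a loop of one such tail by the loops of a much later tail, we see that $XX\subset X$. A nonempty closed subsemigroup of an algebraic group is a subgroup. As $X$ contains the images of generators of the fundamental group of a tail, $X=G$. The claim follows because $\mathcal F$ is finite dimensional.

(2) The trace form on $\A_\tau$ is nondegenerate. Let $W_1,W_2,W_3$ be the row, and let $M_i$ be the $\Bbbk$-span of $\tau(L(W_i))$. Then $\tr(M_iM_l)\subset\Bbbk$ for $i\neq l$, and $\tr(M_1M_2M_3)\subset\Bbbk$. Each $M_i$ spans $\A_\tau$ over $\K$. The first inclusion therefore shows that each $M_i$ is a $\Bbbk$-form of $\A_\tau$ and is dual to each of the other two. So all three are equal to one self-dual form $M$. The second inclusion gives $MM\subset M$. Thus $M$ is a finite dimensional $\Bbbk$-algebra containing generators of $\tau(\pi_1W)$. Hence it contains this group, and $\tr M\subset\Bbbk$.
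\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:tri}}
Let $\rho$ be the semisimplification of the representation of $G$ on $E$. It has the same traces as $\rho_x$.

We use the following remark twice. Let $c$ be a loop in a window $W$, and let $\psi\in\Mod(W)$ be the Dehn twist about the corresponding closed curve. There is a loop $a$ in $W$ crossing this curve once, and then $\psi^k(a)=a\tilde c^{\,k}$ for all $k\in\Z$, where $\tilde c$ is a conjugate of $c^{\pm1}$.

\smallskip
STEP 1. \emph{Let $W,U$ be a row in $\Theta$ such that $\rho(\pi_1U)$ spans $\A_\rho$. Suppose that all traces of $\rho$ on $\pi_1(W\cup U)$ lie in $\K_\theta$. If $\lambda$ is an eigenvalue of $\rho(c)$ for a loop $c$ in $W$, then $\hgt\lambda/\theta$ is infinitesimal.}

Take $\psi,a,\tilde c$ as above. Inverting $\lambda$ if necessary, we may assume that it is an eigenvalue of $\rho(\tilde c)$. Choose $u_l\in\pi_1U$ whose images form a basis of $\A_\rho$. The trace form shows that the $\K_\theta$-span $M$ of $\rho(\pi_1(W\cup U))$ is a $\K_\theta$-form of $\A_\rho$. The functionals $y\mapsto\tr(\rho(u_la)y)$ form a basis of its dual. The algebra $\K_\theta[\rho(\tilde c)]$ has a character sending $\rho(\tilde c)$ to $\lambda$. Extending it linearly to $M$, we find $\beta_l\in\K_\theta$ with
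\[
\lambda^k=\sum_l\beta_l\tr\rho(u_la\tilde c^{\,k})=\sum_l\beta_l\tr\rho\big(\psi^k(u_la)\big)\qquad(k\in\Z).
\]
Let $\Phi$ be the function of Lemma~\ref{lem:rec}(1) for $Q=\{u_la\}$. There is an integer $n$ with $\Phi(0)\leq n\theta$ and $|k|\hgt\lambda\leq\Phi(k)+n\theta$ for all $k$. So $|k|\hgt\lambda\leq2n\theta$ for infinitely many $k$, as required.

\smallskip
STEP 2. \emph{For every loop $c$ in $\Theta$, the eigenvalues of $\rho(c)$ lie in $\T$.}

Let $N$ be as in Theorem~\ref{thm:pr}. Choose a row $W_1,\ldots,W_{N+3}$ of windows in $\Theta$ that span $\rho$, with $c$ in $W_1$. Consider the words of length at most $N$ in their standard loops and the inverses of these. Let $\theta$ be the maximum of $1$ and the heights of the traces of these words. Then all traces on the union of the row lie in $\K_\theta$.

Suppose that $\theta$ is infinite. A word attaining the maximum omits some $W_l$. Let $W$ be the union of the other windows. Dragging $W_l$ around them to the right end gives a row $W,U$ inside the union of the original row, with $\pi_1U$ conjugate to $\pi_1W_l$. By Step~1, the traces of $\rho(L(W))$ lie in the field of all $z$ with $\hgt z/\theta$ infinitesimal. By Lemma~\ref{lem:span}(2), so do all traces on $\pi_1W$. But one of them has height $\theta$.

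Hence $\theta$ is finite, and Step~1 for the row $W_1,W_2$ gives the claim.

\smallskip
Assume now that $G$ is not solvable. Then $\rho$ has an irreducible summand $\sigma$ of dimension at least two. Call a loop $c$ \emph{bad} if $\sigma(c)$ has two eigenvalues whose ratio is not in $\mu$.

\smallskip
STEP 3. \emph{Some tail of $\Theta$ contains no bad loop.}

Suppose not, and take $m$ with $2^m>r$. By Lemma~\ref{lem:span}(1) there is a row $U_1,W_1,\ldots,U_m,W_m$ with two properties. Each $W_i$ contains a bad loop. A polynomial of degree at most $2^m$ in the entries of $\rho$ vanishes on $G$ as soon as it vanishes on some $L(U_i)$.

By the remark above, there are $\alpha_i,c_i\in\pi_1W_i$ such that all the $\alpha_ic_i^k$ are loops and $c_i$ is conjugate to a nonzero power of a bad loop. Passing to a further power, we arrange that distinct eigenvalues of $\rho(c_i)$ are distinct modulo $\mu$. For $u_i\in L(U_i)$ and $k\in\Z^m$, put
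\[
f(k)=\tr\big(\rho(u_1)\rho(\alpha_1c_1^{k_1})\cdots\rho(u_m)\rho(\alpha_mc_m^{k_m})\big)=\sum_\lambda p_\lambda(k)\lambda^k .
\]
Here $\lambda=(\lambda_1,\ldots,\lambda_m)$ runs over the tuples with $\lambda_i$ an eigenvalue of $\rho(c_i)$, we write $\lambda^k=\prod\lambda_i^{k_i}$, and the $p_\lambda$ are polynomials. If $P_{i,\lambda_i}\in\A_\rho$ is the projection onto the generalized eigenspace, then
\[
p_\lambda(0)=\tr\big(\rho(u_1)\rho(\alpha_1)P_{1,\lambda_1}\cdots\rho(u_m)\rho(\alpha_m)P_{m,\lambda_m}\big).
\]
There are at least $2^m$ tuples in which each $\lambda_i$ is an eigenvalue of $\sigma(c_i)$. For such a tuple all the $P_{i,\lambda_i}$ have nonzero component in the matrix algebra $\A_\sigma$, which is a simple factor of $\A_\rho$. So $p_\lambda(0)$ is a nonzero function of $(u_1,\ldots,u_m)\in G^m$. The product of $2^m$ of these functions is nonzero, since $G^m$ is irreducible. By the choice of the $U_i$, we can fix $u_i\in L(U_i)$ so that at least $2^m$ of the polynomials $p_\lambda$ are nonzero.

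By Lemma~\ref{lem:zhang}, the $\Qb$-span $\Lambda$ of $\T$ is a ring graded by the torsion-free group $\T/\mu$. Each $f(k)$ is the trace of a loop, so by Step~2 it is a sum of $r$ elements of $\T$. The coefficients of the $p_\lambda$ are determined by linear equations over $\Lambda$, namely by the values $f(k)$. Hence there is $0\neq b\in\Lambda$ such that all the $bp_\lambda$ have coefficients in $\Lambda$. The supports of $b$ and of the $bp_\lambda(k)$ lie in one finite set $R\subset\T/\mu$, independent of $k$.

For $\lambda\neq\lambda'$ the homomorphism $k\mapsto(\lambda/\lambda')^k$ from $\Z^m$ to $\T/\mu$ is nonzero. So we can choose $k$ such that no nonzero $p_\lambda$ vanishes at $k$, and no translate of $R$ meets two of the sets $R\lambda^k$. The support of
\[
bf(k)=\sum_\lambda bp_\lambda(k)\lambda^k
\]
then meets at least $2^m$ of these sets. But it lies in $r$ translates of $R$. This contradicts $2^m>r$.

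\smallskip
STEP 4. Let $\Theta_1$ be a tail without bad loops, and put $\tau=\sigma\otimes\sigma^*$. This representation is semisimple, and the traces of $\tau(L(\Theta_1))$ are sums of roots of unity. Let $W$ be a large initial part of $\Theta_1$. By Lemma~\ref{lem:span}, the restriction of $\sigma$ to $\pi_1W$ is irreducible, and that of $\tau$ is semisimple with character in $\Qb$. So the latter is defined over $\Qb\subset\C$, and by Lemma~\ref{lem:rec}(2) its conjugacy class has finite orbit. Theorem~\ref{thm:ll} shows that $\tau(\pi_1W)$ is finite for all large $W$.

By the Jordan--Schur theorem, $\tau(\pi_1\Theta_1)$ is virtually abelian. Its closure $\tau(G)$ is connected, and hence abelian. Then $\sigma(G)$ is connected and solvable, which contradicts the choice of $\sigma$. Thus $G$ is solvable, and the proposition is proved. \qed

\section{Homomorphisms $\Gamma\to\GL(n,\C)$}\label{sec:proof}

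\subsubsection{Proof of Proposition~\ref{prop:main}}
There are countably many windows up to isotopy. So by Proposition~\ref{prop:tri} we can fix a window $Z\subset\Sigma'$ of genus two for which the set
\[
X=\{x\in\Omega:\ r(x)\leq10D\text{ and $\rho_x(\pi_1Z)$ is triangularizable}\}
\]
has positive measure. Identify $Z$ with $S_2$ and put $F=F_{10D}$. Up to a null set, $X$ is invariant under $F$. For $x\in X$ the commutator subgroup of $\hat\rho_x(\pi_1Z)$ is nilpotent of class at most $10D$. By Lemma~\ref{lem:magnus} and Proposition~\ref{prop:local}, we have $C(f\gamma)=C(\gamma)$ for all $f\in F$ and all loops $\gamma$ in $\Sigma'$.

Let $y_1,\ldots,y_4$ be standard loops of $Z$, and let $s$ be a loop in a handle of $\Sigma'$ to the right of $Z$. Taking $i$ large and then $j$ large, we find an internal set $X'\subset X$, with more than nine tenths of the measure of $X$, on which the following hold for $k=1,\ldots,4$.
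\begin{itemize}
\item[(a)] $C_{ij}(Z)=\sum_lC_{ij}(y_l)$, and this space meets $C_{ij}(s)$ trivially.
\item[(b)] $C_{ij}(y_ks)$ is the graph of an isomorphism $C_{ij}(s)\to C_{ij}(y_k)$.
\item[(c)] $C_{ij}(f_1(y_ks))=C_{ij}(f_2(y_ks))=C_{ij}(y_ks)$.
\end{itemize}
Each of $f_1,f_2$ moves less than one ninth of $X'$ out of $X'$.

These conditions are internal, so we may return to a single surface. For some arbitrarily large $g$ there is a nonempty set $X_g'\subset\Omega_g$ on which (a)--(c) hold, and such that the graph with vertex set $X'_g$ and edges $(x,xf_1)$, $(x,xf_2)$ has more edges than vertices. Some component of this graph has fundamental group of rank at least two. Let $x=\Gamma\varphi$ be a vertex of it. A spanning tree gives closed paths at $x$ labeled by two noncommuting words $w_1,w_2\in F$ of length at most $2|\Omega_g|$. Then
\[
H=\varphi\langle w_1,w_2\rangle\varphi^{-1}\subset\Gamma_{\varphi Z}.
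\]
The subsurface $Y=\varphi Y_j$ has genus $k_0+j\leq g/5$.

The group $H$ acts on $V/V(Y)$ and preserves $C_{ij}(s)$ and $C_{ij}(Z)$. By (c), applied along the two paths, the subspace $V(\varphi(Y_i\cup y_ks))+V(Y)$ is unchanged when $\varphi$ is replaced by $\varphi w_1$ or by $\varphi w_2$. So $H$ also preserves each $C_{ij}(y_ks)$.

Let $h\in H'$. By the definition of $V(\varphi Z)$, the map $h-1$ sends $V/V(Y)$ into $C_{ij}(Z)$. By (a) and (b), this space meets $C_{ij}(s)$ and each $C_{ij}(y_ks)$ trivially. So $h$ is the identity on those five subspaces, whose sum contains $C_{ij}(Z)$. Thus $H'$ acts trivially on $C_{ij}(Z)$ and on the quotient by it. Hence $H'$ acts on $V/V(Y)$ through an abelian group. This contradicts the choice of $(\Gamma,V)$ as a counterexample. \qed

\subsubsection{Proof of Theorem~\ref{thm:1}}
We first show that $d(g)/g\to\infty$. Suppose that $c=\liminf d(g)/g$ is finite. By Lemma~\ref{lem:factor} it is positive. Choose a large $g$ with $d(g)\leq1.1cg$ and with $d(h)\geq0.9ch$ for all $h\geq4g/5$. Let $V$ be an almost faithful representation of dimension $d(g)$ of a finite index subgroup $\Gamma$ of $\Mod(S_g)$.

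Proposition~\ref{prop:main} gives a subsurface $Y$ and a free group $H\subset\Gamma$ of rank two such that $H''$ acts trivially on $V/V(Y)$. Let $W$ be a subsurface with one boundary component and genus at least $4g/5$ that is disjoint from $Y$ and supports $H$. The restriction of $V$ to $\Gamma_W$ is almost faithful, so it has an almost faithful composition factor $B$. Since
\[
\dim B\geq0.72cg>\tfrac12\dim V,
\]
this factor has multiplicity one. By Lemma~\ref{lem:mult}, applied to $\Gamma_Y\times\Gamma_W$, it occurs in $V/V(Y)$. So the nonabelian group $H''$ acts trivially on $B$, a contradiction.

Now let $S$ be any surface of large genus $g$, and embed $S_{g-1}$ in it. A representation of dimension at most $Dg<d(g-1)$ of a finite index subgroup of $\Mod(S)$ pulls back to a representation of a finite index subgroup of $\Mod(S_{g-1})$ that is not almost faithful. By Lemma~\ref{lem:normal} its kernel contains a nonabelian free group. This group meets the central subgroup $\Delta$ trivially, so it injects into $\Mod(S)$. \qed

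\section{Algebraic groups and nonorientable surfaces}

\subsubsection{Proof of Corollary~\ref{cor:2}}
An embedding would give a homomorphism from a finite index subgroup $\Gamma$ of $\Mod(S_{g-1})$ to the identity component of $G$, with kernel in $\Delta$. The quotient of this component by its largest solvable normal subgroup is a product of adjoint simple groups. By Lemma~\ref{lem:normal}, the projection of $\Gamma$ to one of them has kernel in $\Delta$.

A faithful action of a torus is generically free, so this simple group has rank at most $Dg$. It therefore embeds in ${\rm PGL}(n,\C)$ with $n\leq\max(2Dg+1,248)$. The preimage in ${\rm SL}(n,\C)$ of the image of $\Gamma$ is finitely generated, so it is virtually torsion-free by Selberg's lemma. Hence the projective representation lifts on a subgroup of finite index, and $d(g-1)\leq n$. This is false for large $g$. \qed

\subsubsection{Proof of Theorem~\ref{thm:3}}
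A nonorientable surface of genus $g$ contains $S_h$ with $h=\lfloor(g-1)/2\rfloor$, and the complement is not a disc. For large $g$ we have $Dg<d(h)$. The last paragraph of the proof of Theorem~\ref{thm:1} now applies with $S_h$ in place of $S_{g-1}$. \qed

\end{document}
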